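\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{Asymptotic almost periodicity of solutions\\ of the sine-Gordon equation on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every finite energy solution of the sine-Gordon equation on the circle converges to an almost periodic solution as $t\to\pm\infty$, and that every finite energy solution of the sinh-Gordon equation is almost periodic. For the sine-Gordon equation, exact almost periodicity holds on an open dense set of data and, in a weaker topology, almost surely for the Gibbs measure.
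\end{abstract}

\section{Introduction}

In this paper we determine the long time behaviour of the solutions of the sine-Gordon and the sinh-Gordon equation on the circle $\R/\Z$,
\begin{equation}\label{eq}
u_{tt}-u_{xx}+m^2f(u)=0,\qquad f=\sin\quad\text{or}\quad f=\sinh .
\end{equation}
The mass $m>0$ is arbitrary, so by scaling all periods are covered. Fix $Q\in\Z$, with $Q=0$ if $f=\sinh$. For $N\in\Z_{\ge0}$ let $\HH^N$ be the space of real pairs $z=(u,v)$ with
\[
u(x+1)=u(x)+2\pi Q,\qquad u_x,\,v\in H^N(\R/\Z),
\]
and let $d_N$ be the distance of $H^{N+1}\times H^N$. If $f=\sin$ we identify $u$ with $u+2\pi$ and use the quotient distance. By d'Alembert's formula and conservation of energy, \eqref{eq} defines a continuous global flow $z(t)=(u(t),u_t(t))$ on $\HH^N$, whose orbits are bounded in the energy space $\HH^0$. A continuous curve in a complete metric space is {\em almost periodic} if its translates are precompact for uniform convergence on $\R$.

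Put $q=u$ if $f=\sin$ and $q=iu$ if $f=\sinh$, and let $\mu=m/4$, $\varphi=-(q_x+q_t)/4$. Equation \eqref{eq} is the compatibility condition of $\Phi_x=U\Phi$, $\Phi_t=V\Phi$, where
\begin{equation}\label{lax}
\begin{aligned}
U&=-i\mu\lambda\sigma+\varphi J+i\mu\lambda^{-1}R(-q)\sigma,\\
V&=-i\mu\lambda\sigma+\varphi J-i\mu\lambda^{-1}R(-q)\sigma .
\end{aligned}
\end{equation}
Here $\lambda\in\C^*=\C\setminus\{0\}$ and
\[
\sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad R(q)=e^{qJ}.
\]
Without its last term, the equation $\Phi_x=U\Phi$ is a Zakharov--Shabat (ZS) system. Let $\Phi(x,t,\lambda)$ be the solution with $\Phi(0,0,\lambda)=I$, and set
\[
M(\lambda):=\Phi(1,0,\lambda),\qquad \Delta(\lambda)\equiv\Delta(\lambda,z):=\tr M(\lambda).
\]
The function $\Delta$ is holomorphic on $\C^*$ and is conserved by the flow.

\begin{thm}\label{T1}
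Let $f=\sin$ and $N\ge0$. For every solution $z(t)$ in $\HH^N$ there are unique almost periodic solutions $z^\pm:\R\to\HH^N$ such that
\[
d_N\big(z(t),z^\pm(t)\big)\to0\quad\text{as}\quad t\to\pm\infty .
\]
\end{thm}

\begin{rem}
The solution itself need not be almost periodic. An example is the separatrix $u=4\arctan(e^{mt})-\pi$ of the pendulum.
\end{rem}

\begin{cor}\label{C1}
Let $f=\sin$. If $z(\tau_j)\to z(0)$ in $\HH^N$ for a sequence with $|\tau_j|\to\infty$, then $z(t)$ is almost periodic. In particular, for any invariant Borel probability measure on $\HH^N$, almost every solution is almost periodic.
\end{cor}

\begin{thm}\label{T2}
Let $N\ge0$.
\begin{itemize}
\item[(i)] If $f=\sinh$, every solution in $\HH^N$ is almost periodic in $\HH^N$.
\item[(ii)] If $f=\sin$, the same is true for every solution for which $\Delta^2-4$ has no multiple zero off the real axis. This condition holds on an open dense subset of $\HH^N$ and, if $Q=0$, for all data of sufficiently small energy.
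\end{itemize}
\end{thm}

For the sine-Gordon equation the energy need not be finite. Let $\CC$ be the space of pairs $(u,w_x)$, where $u$ and $w$ are continuous, $u(x+1)=u(x)+2\pi Q$, $w(0)=0$, and the distribution $w_x$ is $1$-periodic. We use the supremum norm of $(u,w)$ on $[0,1]$. Again by d'Alembert's formula, the flow extends continuously to $\CC$.

The space $\CC$ carries the {\em Gibbs measure} of temperature $T>0$. To define it, let $u(0)$ be uniform modulo $2\pi$, let $T^{-1/2}(u-u(0)-2\pi Qx)$ be a Brownian bridge and $T^{-1/2}w$ a Brownian motion, all independent. Then weight this law by a normalized multiple of $\exp\big(m^2T^{-1}\int_0^1\cos u\,dx\big)$.

\begin{thm}\label{T3}
Let $f=\sin$.
\begin{itemize}
\item[(i)] For every solution in $\CC$ there are almost periodic curves $\gamma^\pm:\R\to L^2(\R/\Z)$ with $\|e^{iu(t)}-\gamma^\pm(t)\|_{L^2}\to0$ as $t\to\pm\infty$.
\item[(ii)] For almost every initial datum with respect to the Gibbs measure, $t\mapsto e^{iu(t)}$ is almost periodic in $L^2(\R/\Z)$.
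\end{itemize}
\end{thm}

The proofs start from the method that Kappeler, Schaad and Topalov \cite{KST} developed for ZS operators. One builds two special solutions by a vector-valued WKB ansatz, stops the ansatz exactly at the regularity of the potential, and relates the two exponents by the Wronskian identity. In Section \ref{S2} we first use such solutions to show that isospectral sets are compact in $\HH^N$. We then apply the Wronskian identity to the exact Floquet solutions. It shows that their growth rate in time is a harmonic function on the spectral curve, and leads to a bound which is uniform for all times.

In Section \ref{S3} this bound and Liouville's theorem show that $z(t)$ is a continuous function of countably many rotating phases and of linear flows on Grassmannians, attached to the non-real multiple zeros of $\Delta^2-4$. The theorems follow from this. We neither use nor construct action-angle variables, and we obtain no rate of convergence.

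\vspace{0.3cm}

\noindent{\em Related work:}
Almost periodicity of all spatially periodic solutions is known for several integrable equations with a selfadjoint Lax operator, for instance KdV \cite{MT} and the defocusing NLS equation \cite{GK}. The work closest to ours is that of McKean \cite{Mc}, who studied \eqref{eq} with smooth data by means of its spectral curve. The picture of the sinh-Gordon flow as a linear motion on a torus goes back to that paper, and Theorem \ref{T2} (i) establishes its main dynamical consequence in the energy space. Kappeler and Widmer \cite{KW1,KW2} developed the spectral theory and the normalized differentials needed for a construction of angle variables.

For the sine-Gordon equation the spectral problem is not selfadjoint \cite{FM}. The finite gap solutions are classical \cite{BBEIM}, and Ercolani, Forest and McLaughlin \cite{EFM} related non-real double points of the spectrum to homoclinic orbits. To our knowledge, the behaviour of an arbitrary solution, with infinitely many gaps and with multiple points of any order, has not been determined before, even for smooth data. For Gibbs measures of one-dimensional wave equations see \cite{MV}.

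Some tools come from elsewhere. Deducing compactness from trace formulas is customary in inverse spectral theory, cf.\ \cite{MT}. Abelian integrals with imaginary periods are basic in finite gap theory \cite{BBEIM}, and their unitary characters serve as coordinates in the work of Sodin and Yuditskii \cite{SY}. The description of solutions by subspaces on which the flow acts linearly is due to Sato and to Segal and Wilson \cite{SW}.

\vspace{0.3cm}

\noindent{\em Notation:}
We write $|A|$ for the operator norm of a $2\times2$ matrix and $A^\vee$ for its adjugate, so that $|A^\vee|=|A|$. Let $e^{L(\lambda)}$ be the spectral radius of $M(\lambda)$, and put
\[
\alpha:=\mu|\im\lambda|,\qquad\beta:=\mu|\im\lambda^{-1}|,\qquad G:=\alpha+\beta-L,
\]
\[
\mathcal Z:=\{\lambda\in\C^*:\Delta^2=4\},\qquad \mathcal B:=\{\lambda\in\R\setminus\{0\}:|\Delta|\le2\}.
\]
Elementary properties of $\Phi$ and $\Delta$ are collected in Appendix A.

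\section{Special solutions}\label{S2}

We begin at a fixed time, with $z\in\HH^N$. In terms of $\kappa:=-i\mu\lambda$,
\[
U=\begin{pmatrix}\kappa+\mu^2\kappa^{-1}\cos q&\varphi+\mu^2\kappa^{-1}\sin q\\
-\varphi+\mu^2\kappa^{-1}\sin q&-\kappa-\mu^2\kappa^{-1}\cos q\end{pmatrix}.
\]
Following \cite{KST} we make the ansatz
\[
F_N:=e^{\int_0^xd}\begin{pmatrix}1\\a\end{pmatrix},\qquad
a:=\sum_{k=1}^N\frac{r_k}{(2\kappa)^k},\qquad d:=U_{11}+U_{12}a .
\]
Then $UF_N-F_N'=e^{\int_0^xd}\,(0,b)^T$ with $b:=U_{21}-2U_{11}a-U_{12}a^2-a'$. Choose $r_0:=0$, $r_1:=-\varphi$ and, for $1\le k\le N$,
\[
r_{k+1}:=-r_k'-\varphi\sum_{i+j=k}r_ir_j
+2\mu^2\Big(\delta_{k1}\sin q-2r_{k-1}\cos q-\sin q\sum_{i+j=k-1}r_ir_j\Big).
\]
By induction, $r_k-(-1)^k\varphi^{(k-1)}$ is a polynomial in $\cos q$, $\sin q$ and the derivatives of $\varphi$ and $q_x$ of order at most $k-3$. Thus $r_1,\dots,r_N\in H^1$ and $r_{N+1}\in L^2$. With this choice,
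\begin{equation}\label{defect}
b=\frac{r_{N+1}}{(2\kappa)^N}+\sum_{k>N}\frac{b_k}{(2\kappa)^k},
\end{equation}
where the sum is finite and the $b_k\in H^1$ do not contain $\varphi^{(N)}$.

Let a tilde denote the substitution $\kappa\mapsto-\kappa$. Since $U=J\tilde UJ^{-1}$, a second special solution is $-J\tilde F_N$. The vector parts of the two solutions form the periodic matrix
\[
T_N:=\begin{pmatrix}1&-\tilde a\\a&1\end{pmatrix},\qquad W:=\det T_N=1+a\tilde a .
\]
For large $\kappa$, the substitution $\psi=T_N\chi$ turns $\psi'=U\psi$ into $\chi'=D\chi$, where
\begin{equation}\label{D}
D=\begin{pmatrix}d+\tilde ab/W&-\tilde b/W\\ b/W&\tilde d+a\tilde b/W\end{pmatrix}.
\end{equation}
Both off-diagonal entries are of order $\kappa^{-N}$. This allows us to expand the Floquet exponent up to order $2N+1$. Give $\partial_x^j\varphi$ and $\partial_x^jq_x$ the weight $j+1$, and give $\cos q$ and $\sin q$ the weight $0$.

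\begin{prop}\label{P1}
For every $N\ge0$ there is a polynomial $\mathcal P_N$ such that, for $z\in\HH^N$,
\[
I_N(z):=\int_0^1\big((\varphi^{(N)})^2+\mathcal P_N\big)\,dx
\]
is determined by $\Delta(\cdot,z)$. The variables of $\mathcal P_N$ are $\cos q$, $\sin q$, the derivatives of $\varphi$ and $q_x$ of order at most $N-1$, and $\varphi^{(N)}$, which enters at most linearly. Its monomials have weight at most $2N+2$, and $\mathcal P_0=-2\mu^2\cos q$.
\end{prop}

\begin{proof}
Let $\kappa\to+\infty$. A periodic solution $y$ of
\[
y'+2\kappa y=D_{21}-(D_{11}-D_{22}-2\kappa)y-D_{12}y^2
\]
gives a Floquet solution of $\chi'=D\chi$ proportional to $(1,y)^T$, with multiplier $\rho=\exp\int_0^1(D_{11}+D_{12}y)\,dx$. On periodic functions, $K:=(\partial_x+2\kappa)^{-1}$ has norm $O(\kappa^{-1/2})$ from $L^2$ to $L^\infty$. On $L^2$, the operator $2\kappa K$ has norm at most $1$ and tends strongly to the identity.

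As $D_{11}-D_{22}-2\kappa$ is bounded in $L^2$, the contraction principle yields a solution with $\|y\|_{L^\infty}=O(\kappa^{-N-1/2})$. Inserting this bound into the equation and using \eqref{defect} and \eqref{D}, we get
\[
(2\kappa)^{N+1}y\to r_{N+1},\qquad (2\kappa)^ND_{12}\to(-1)^{N+1}r_{N+1}\qquad\text{in }L^2 .
\]
Moreover $D_{11}=\kappa+\sum_{k\ge1}d_k(2\kappa)^{-k}$, with convergence in $L^2$. Hence
\[
\log\rho=\kappa+\sum_{k=1}^{2N+1}\frac{\int_0^1d_k\,dx}{(2\kappa)^k}
+(-1)^{N+1}\frac{\int_0^1r_{N+1}^2\,dx}{(2\kappa)^{2N+1}}+o(\kappa^{-2N-1}).
\]
The left side is the principal logarithm of the larger root of $\rho^2-\Delta\rho+1$. So $\Delta$ determines $I_N:=\int_0^1\big(r_{N+1}^2+(-1)^{N+1}d_{2N+1}\big)dx$.

By the recursion, $r_k$ has weight at most $k$ and $d_k$ has weight at most $k+1$. In $D_{11}$ the derivative $\varphi^{(N)}$ occurs only through $b$, hence at most linearly. For $N=0$ we have $a=0$ and $d_1=2\mu^2\cos q$.
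\end{proof}

\begin{cor}\label{compact}
For every $z_0\in\HH^N$, the set $\{z\in\HH^N:\Delta(\cdot,z)=\Delta(\cdot,z_0)\}$ is compact. In particular, all orbits in $\HH^N$ are precompact.
\end{cor}

\begin{proof}
By \eqref{inv}, not only $I_k(u,v)$ but also $I_k(-u,v)$ is constant on this set, for $0\le k\le N$. The leading terms of these functionals are nonzero multiples of $\|\partial_x^k(u_x\pm v)\|_{L^2}^2$. For $k=0$ their sum is
\[
\frac14\int_0^1\Big(\frac{q_x^2+q_t^2}2-m^2\cos q\Big)dx .
\]
So the energy is constant on the set, which is therefore bounded in $\HH^0$.

Let $N\ge1$ and $X:=1+\|u_x\|_{H^N}+\|v\|_{H^N}$. Consider a monomial of $\mathcal P_N$ with $n\ge2$ factors of positive weight, which are derivatives of orders $j_1,\dots,j_n$. Then
\[
\textstyle\sum_i j_i+\frac n2-1\le2N-\frac12 .
\]
For $n=2$ this holds because at most one $j_i$ equals $N$, and for $n\ge3$ it follows from the bound on the weight. Estimate the two factors of highest order in $L^2$ and the others in $L^\infty$. By the Gagliardo--Nirenberg inequalities and the bound in $\HH^0$, these norms are $O(X^{j_i/N})$ and $O(X^{(j_i+1/2)/N})$, respectively. Monomials with $n\le1$ contribute $O(X)$. Thus $X^2\le CX^{2-1/(2N)}$, and the set is bounded in $\HH^N$.

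Now let $N\ge0$. Every sequence in the set has a weakly convergent subsequence $z_j\rightharpoonup z$. The matrices $U$ converge weakly in $L^2$, so by Arzel\`a--Ascoli the fundamental solutions converge uniformly on $[0,1]$. Hence $z$ belongs to the set. All variables of $\mathcal P_N$ other than $\varphi^{(N)}$ converge uniformly, so $\int\mathcal P_N\,dx$ converges. Since $I_N(\pm u_j,v_j)=I_N(\pm u,v)$, the norms of $\partial_x^N(\partial_xu_j\pm v_j)$ converge to those of the weak limits. Thus $z_j\to z$ in $\HH^N$.
\end{proof}

We turn to the time dependence of the Floquet solutions. Fix a solution in $\HH^0$. Let $\Sigma$ be the normalization of the curve
\[
\rho^2-\Delta(\lambda)\rho+1=0,\qquad\lambda\in\C^* .
\]
It is a two-sheeted branched covering of $\C^*$, possibly disconnected. We regard functions of $\lambda$ as functions on $\Sigma$, and write $p\mapsto p^*$ for the exchange of sheets, $\rho\mapsto\rho^{-1}$. The function $\ell:=\log|\rho|$ is harmonic on $\Sigma$, and $|\ell|=L$. Put
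\[
A(p):=M-\rho^{-1}I,\qquad P(p):=\frac{A(p)}{\rho-\rho^{-1}},\qquad g_{x,t}(p):=\log|\Phi(x,t)A(p)| .
\]
Away from $\mathcal Z$, $P(p)$ is the spectral projection of $M$ for the eigenvalue $\rho$. So the columns of $\Phi A$ are Floquet solutions. The function $g_{x,t}$ is subharmonic on $\Sigma$.

\begin{lem}\label{wron}
There is $C>0$ such that the following holds for all $x,t\in\R$ and $p\in\Sigma$.
\begin{itemize}
\item[(i)] $\log|\Delta^2-4|\le g_{x,t}(p)+g_{x,t}(p^*)\le2(\alpha+\beta)+C$.
\item[(ii)] $g_{x,t}(p)=g_{x,t}(p^*)$ if $\lambda\in\mathcal B$.
\item[(iii)] If $\pm\ell(p)\ge0$, then
\[
g_{x,t}(p)\le\alpha+\beta\pm\big(x(\alpha+\beta)+t(\alpha-\beta)\big)+(1+|x|+|t|)(|G|+C).
\]
\end{itemize}
\end{lem}

\begin{proof}
(i) We have $A(p^*)^\vee=-A(p)$, and $\Phi^\vee=\Phi^{-1}$ by the Wronskian identity. Since $A=A(p)$ has rank at most one,
\[
|\Phi A(p)|\,|\Phi A(p^*)|=|\Phi A|\,|A\Phi^{-1}|=|A|\,|\Phi A\Phi^{-1}| .
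\]
Each of the last two factors is at least $|\tr A|=|\Delta^2-4|^{1/2}$. By \eqref{Mxt}, each is at most $Ce^{\alpha+\beta}$.

(ii) Here $\lambda$ is real and $\bar\rho=\rho^{-1}$, so the claim follows from \eqref{sym}.

(iii) Let $n$ be an integer with $|x|+|t|\le n\le|x|+|t|+1$. Then
\[
|\Phi(x,t)A|=e^{-nL}\,|\Phi(x\pm n,t)A| .
\]
Apply \eqref{growth} to $\Phi(x\pm n,t)$, noting that
\[
|x\pm n+t|\,\alpha+|x\pm n-t|\,\beta=n(\alpha+\beta)\pm\big(x(\alpha+\beta)+t(\alpha-\beta)\big).\qedhere
\]
\end{proof}

The next lemma plays the part of the vanishing lemma of \cite{KST}: the growth rates of the two Floquet solutions cancel. Since both are subharmonic, both are harmonic.

\begin{lem}\label{h}
There is a harmonic function $h$ on $\Sigma$ with $h(p^*)=-h(p)$ and $h(-\lambda,\rho)=h(\lambda,\rho)$, which vanishes over $\mathcal B\setminus\mathcal Z$ and satisfies
\begin{equation}\label{hbound}
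|h\mp(\alpha-\beta)|\le|G|+C\qquad\text{where }\pm\ell\ge0 .
\end{equation}
\end{lem}

\begin{proof}
For $t\ge1$ the subharmonic functions $t^{-1}g_{0,t}$ are locally uniformly bounded above, by Lemma \ref{wron} (iii). By (i) they are then bounded in $L^1_{\rm loc}$. According to \cite{Ho}, Theorem 4.1.9, such a family has a subsequence $t_j\to\infty$ converging in $L^1_{\rm loc}$ to a subharmonic function $h$, and
\[
\limsup_{j\to\infty} t_j^{-1}g_{0,t_j}(p)\le h(p)\qquad\text{for every }p .
\]
By (i), the subharmonic function $h(p)+h(p^*)$ vanishes almost everywhere, hence everywhere. So $-h$ is subharmonic as well, and $h$ is harmonic.

Over a point of $\mathcal B\setminus\mathcal Z$, (i) and (ii) show that $g_{0,t}(p)$ is bounded in $t$. Hence $h(p)\ge0$ and $h(p^*)\ge0$, so that $h(p)=0$. The symmetry in $\lambda$ is inherited from \eqref{sym}. Finally, (iii) gives $h\le\pm(\alpha-\beta)+|G|+C$ almost everywhere on $\{\pm\ell>0\}$, and by continuity on its closure $\{\pm\ell\ge0\}$. Using this at $p$ and at $p^*$ we obtain \eqref{hbound}.
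\end{proof}

\begin{prop}\label{key}
There is $C>0$ such that for all $x,t\in\R$ and $p\in\Sigma$,
\[
|\Phi(x,t)A(p)|\le C\exp\big(\alpha+\beta+x\ell(p)+th(p)\big).
\]
\end{prop}

\begin{proof}
Let $\Lambda:=\alpha+\beta$ if $f=\sin$ and $\Lambda:=L$ if $f=\sinh$. In the first case $M\in SU(2)$ for real $\lambda$, so $\mathcal B=\R\setminus\{0\}$. In the second case $|\rho|\ne1$ off $\mathcal B$, by \eqref{form}. In both cases $\Lambda$ is therefore continuous, zero on $\mathcal B$, and harmonic off $\mathcal B$. Fix $(x,t)$ and consider
\[
s(\lambda):=\max_{p\text{ over }\lambda}\big(g_{x,t}(p)-x\ell(p)-th(p)\big)-\Lambda(\lambda).
\]
The function $e^s$ is continuous, and $s$ is subharmonic off $\mathcal B$. By Lemma \ref{wron} (iii) and \eqref{hbound},
\begin{equation}\label{sbound}
s\le3(1+|x|+|t|)(|G|+C).
\end{equation}
As $G$ is bounded by Lemma \ref{A2}, $s$ is bounded above.

Over $\mathcal B\setminus\mathcal Z$ the functions $\alpha,\beta,\Lambda,\ell,h$ vanish. There, Lemma \ref{wron} (i), (ii) gives $s\le C$, with $C$ independent of $(x,t)$. We now use the extended maximum principle (\cite{Ra}, Theorem 3.6.9): for a subharmonic function which is bounded above on a domain with non-polar boundary, a polar set of boundary points may be ignored. The set $\mathcal Z\cup\{0,\infty\}$ is countable, and $\mathcal B$ contains intervals. Hence $s\le C$ everywhere. Since $|\Lambda-\alpha-\beta|\le|G|$, the claim follows.
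\end{proof}

\section{Proof of the main results}\label{S3}

We first attach to a solution in $\HH^N$ a curve $\xi(t)$ in a compact metric space.

Cover $\C^*$ by countably many open discs $D_i\subset\C^*$, each of which meets $\mathcal Z$ at most in its centre $\lambda_i$. The part of $\Sigma$ over $D_i$ consists of one or two discs. On it choose a holomorphic function $\theta_i$ with $\re\theta_i=h$. Replacing $\theta_i$ by its odd part, we may assume that $\theta_i(p^*)=-\theta_i(p)$. Then
\begin{equation}\label{Theta}
\Theta_i:=\theta_i(p)\big(P(p)-P(p^*)\big)=\frac{\theta_i}{\rho-\rho^{-1}}\,(M-M^{-1})
\end{equation}
is a traceless meromorphic matrix function on $D_i$, and $\Theta_i^2=\theta_i^2I$ is holomorphic. By Lemma \ref{poles}, $\Theta_i$ can have a pole only if $\lambda_i$ is a non-real multiple zero of $\Delta^2-4$. Along with each pair $(D_i,\theta_i)$ we include in the family its image under $\lambda\mapsto-\lambda$, which the symmetry of $h$ allows.

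Over a nonempty intersection $D_i\cap D_{i'}$, the function $\theta_i-\theta_{i'}$ has real part zero. It is thus locally constant, with two opposite imaginary values. Let $(\omega_n)$ list the absolute values of these constants for all pairs $i,i'$.

Suppose that $\Theta_i$ has a pole of order $k\ge1$. Let $\OO$ be the ring of holomorphic germs at $\lambda_i$, and put $\zeta=\lambda-\lambda_i$. The module $\mathcal M_i:=\OO^2+\Theta_i\OO^2$ is invariant under $\Theta_i$, and $\zeta^k\mathcal M_i\subset\OO^2$. So $\Theta_i$ acts linearly on the finite dimensional space $E_i:=\mathcal M_i/\zeta^k\mathcal M_i$. Note that
\[
e^{t\Theta_i}=\cosh(t\theta_i)\,I+\frac{\sinh(t\theta_i)}{\theta_i}\,\Theta_i ,
\]
where both coefficients are holomorphic in $\lambda$. The module
\[
\LL_i(t):=e^{t\Theta_i}\OO^2
\]
lies between $\zeta^k\mathcal M_i$ and $\mathcal M_i$. We regard it as a point of the Grassmannian of $E_i$, where it moves by a linear flow. Finally, put
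\[
\xi(t):=\Big((e^{i\omega_nt})_n,\ (\LL_i(t))_i\Big).
\]
This is a curve in a countable product of circles and Grassmannians. We fix a metric for the product topology.

\begin{prop}\label{factor}
If $\operatorname{dist}(\xi(t_j),\xi(t_j'))\to0$, then $d_N(z(t_j),z(t_j'))\to0$. Consequently $z(t)=\mathcal F(\xi(t))$ for a continuous map $\mathcal F$ from the compact set $\overline{\xi(\R)}$ to $\HH^N$.
\end{prop}

\begin{proof}
By Corollary \ref{compact} we may assume that $z(t_j)\to z_\infty$ and $z(t_j')\to z_\infty'$ in $\HH^N$, and that $\xi(t_j)$ and $\xi(t_j')$ have the same limit. We must show that $z_\infty=z_\infty'$. On $D_i$ set
\[
Y^i_t(x,\lambda):=\Phi(x,t,\lambda)\,e^{-t\Theta_i(\lambda)}=\sum_{p\text{ over }\lambda}e^{-t\theta_i(p)}\,\Phi(x,t)P(p).
\]
This matrix has determinant $1$, and $\zeta^kY^i_t$ is holomorphic, where $k\ge0$ is the order of the pole of $\Theta_i$. Fix $x$. By Proposition \ref{key}, $Y_t^i$ is locally bounded on $D_i\setminus\{\lambda_i\}$, uniformly in $t$. By the maximum principle, the same holds for $\zeta^kY^i_t$ on $D_i$.

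After passing to a subsequence, $Y^i_{t_j}$ and $Y^i_{t_j'}$ therefore converge for every $i$, locally uniformly off $\lambda_i$, to meromorphic limits $Y^i$ and $Y'^i$. It suffices to arrange this at $x=0$, because $\Phi(x,t_j)\Phi(0,t_j)^{-1}$ converges to the fundamental solution of $z_\infty$, and likewise for $t_j'$. Put
\[
Z^i:=Y^i(Y'^i)^{-1}.
\]
If $U$ and $U'$ denote the matrices \eqref{lax} of $z_\infty$ and $z_\infty'$, then
\begin{equation}\label{Zx}
\partial_xZ^i=UZ^i-Z^iU' .
\end{equation}

{\em The $Z^i$ agree on overlaps.} On $(D_i\cap D_{i'})\setminus\mathcal Z$ we have
\[
Y^i_{t_j}\big(Y^i_{t_j'}\big)^{-1}=Y^{i'}_{t_j}\;e^{-(t_j-t_j')(\Theta_i-\Theta_{i'})}\;\big(Y^{i'}_{t_j'}\big)^{-1}.
\]
The middle factor tends to $I$, since $e^{i\omega_n(t_j-t_j')}\to1$ for all $n$. So the $Z^i$ define one meromorphic function $Z(x,\cdot)$ on $\C^*$. By \eqref{sym} and the symmetry of the covering,
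\begin{equation}\label{Zsym}
Z(x,-\lambda)=JZ(x,\lambda)J^{-1}.
\end{equation}

{\em $Z$ has no poles.} Let $\Theta_i$ have a pole, and let $\LL$ be the common limit of $\LL_i(t_j)$ and $\LL_i(t_j')$. All these spaces lie between $\zeta^k\OO^2$ and $\zeta^{-k}\OO^2$, so membership in them is decided by finitely many Laurent coefficients. By definition, $Y^i_t$ maps $\LL_i(t)$ onto $\OO^2$. The columns of $(Y^i_{t_j'})^{-1}$ thus lie in $\LL_i(t_j')$, and in the limit those of $(Y'^i)^{-1}$ lie in $\LL$.

Given $\psi\in\LL$, there are $\psi_j\in\LL_i(t_j)$ such that $\psi_j-\psi$ is a Laurent polynomial with exponents between $-k$ and $k-1$, which tends to $0$. The principal part of $Y^i_{t_j}\psi_j$ vanishes, hence so does that of $Y^i\psi$. Applied to the columns of $(Y'^i)^{-1}$, this shows that $Z$ is holomorphic at $\lambda_i$.

{\em $Z$ does not depend on $\lambda$.} Since $P(p^*)^\vee=P(p)$,
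\[
Y^i_t\big(Y^i_{t'}\big)^{-1}=\sum_{p\text{ over }\lambda}e^{-(t-t')\theta_i(p)}\;\Phi(x,t)P(p)\;\big(\Phi(x,t')P(p^*)\big)^\vee .
\]
Apply Proposition \ref{key} at $p$ and at $p^*$. The exponents containing $x$, $t$ and $t'$ cancel, and we obtain
\begin{equation}\label{Zbound}
|Z(x,\lambda)|\le C\,\frac{e^{2(\alpha+\beta)}}{|\Delta^2-4|}.
\end{equation}
By Lemma \ref{A2}, the right side is bounded on a sequence of circles tending to $\infty$ and on a sequence shrinking to $0$. Hence $Z(x,\cdot)$ is bounded on $\C^*$, and so it is constant.

By \eqref{Zsym}, $Z(x)$ commutes with $J$. The coefficient of $\lambda$ in \eqref{Zx} shows that it also commutes with $\sigma$. So $Z(x)$ is scalar. Being continuous and of determinant $1$, it is identically $I$ or $-I$. Now \eqref{Zx} reads $U=U'$. The coefficient of $\lambda^{-1}$ shows that the two functions $q$ differ by a constant in $2\pi\Z$, and the coefficient of $\lambda^0$ then gives $z_\infty=z_\infty'$.

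Thus $\xi(t)\mapsto z(t)$ is well defined and uniformly continuous on $\xi(\R)$. It extends to the closure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Apply Lemma \ref{grass} to each $\LL_i(t)$. A curve in a countable product is almost periodic if its components are. So there is an almost periodic curve $\xi^+$ with $\operatorname{dist}(\xi(t),\xi^+(t))\to0$ as $t\to+\infty$.

Choose $\tau_j\to+\infty$ with $\xi^+(\cdot+\tau_j)\to\xi^+$ uniformly. Then $\xi(t+\tau_j)\to\xi^+(t)$ for every $t$, so $\xi^+$ takes values in $\overline{\xi(\R)}$. Put $z^+:=\mathcal F\circ\xi^+$. As $\mathcal F$ is uniformly continuous, $z^+$ is almost periodic and $d_N(z(t),z^+(t))\to0$. Moreover $z^+(t)=\lim z(t+\tau_j)$, so $z^+$ is a solution by continuity of the flow.

The distance between two almost periodic curves is an almost periodic function. If it tends to zero, it vanishes identically, which proves uniqueness. The case $t\to-\infty$ is the same.
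\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Suppose that $\tau_j\to+\infty$ along a subsequence; the other case is symmetric. For every $t$ we have $z(t)=\lim z(t+\tau_j)=\lim z^+(t+\tau_j)$. A subsequence of the translates $z^+(\cdot+\tau_j)$ converges uniformly, so $z$ is almost periodic. The second assertion follows from Poincar\'e's recurrence theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
If $\Delta^2-4$ has no non-real multiple zero, then $\xi(t)=(e^{i\omega_nt})_n$ is almost periodic, and so is $z=\mathcal F\circ\xi$. For $f=\sinh$ this is always the case, by \eqref{form}.

Let $f=\sin$. Let $\mathcal G$ be the set of $z\in\HH^N$ for which all non-real zeros of $\Delta^2-4$ are simple and all real zeros have order at most two. The zeros are symmetric about the real axis. So a disc centred on that axis which contains just two zeros contains no non-real multiple zero.

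By Lemma \ref{A2} (iii), near any given point of $\HH^N$ the condition defining $\mathcal G$ can therefore fail only in a fixed compact annulus. Rouch\'e's theorem and the same symmetry show that $\mathcal G$ is open, and Lemma \ref{generic} shows that it is dense. At $z=0$ we have $\Delta^2-4=-4\sin^2\big(\mu(\lambda-\lambda^{-1})\big)$, whose zeros are real and double. So $0\in\mathcal G$. Openness for $N=0$ gives the statement on small energy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
For $z=(u,w_x)\in\CC$, the primitive $\chi:=-(u-u(0)+w)/4$ of $\varphi$ is continuous. The fundamental solution of $\Phi_x=U\Phi$ is $R(\chi)\Psi$, where $\Psi(0)=I$ and
\begin{equation}\label{Psi}
\Psi_x=-i\mu\big(\lambda S_+-\lambda^{-1}S_-\big)\Psi,\qquad S_+=R(-2\chi)\sigma,\quad S_-=R(-2\chi-u)\sigma .
\end{equation}
The matrices $S_\pm$ are real, symmetric, traceless and of norm $1$, and $S_+S_-=R(u)$. Formula \eqref{Psi} extends $\Phi$ continuously, and $\Delta$ analytically, to $\CC$. By density, Lemma \ref{A1} remains valid, with $C=0$. So do Lemmas \ref{wron}, \ref{h} and \ref{poles}, whose proofs for $f=\sin$ use nothing else. It remains to replace Lemma \ref{A2} and Corollary \ref{compact}.

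We first show that
\begin{equation}\label{type}
G(iy)=o(y+y^{-1})\qquad\text{as }y\to\infty\text{ and as }y\to0+ .
\end{equation}
We have $G\ge0$ by \eqref{growth}. For small $\delta>0$ choose a smooth $\chi_\delta$ such that $\chi-\chi_\delta$ is periodic and bounded by $\delta$. After the periodic change of gauge $R(\chi-\chi_\delta)$, the system at $\lambda=iy$, $y\ge1$, reads
\[
\psi'=\big(\mu y\,R(2\chi_\delta-2\chi)\sigma+O_\delta(1)\big)\psi .
\]
For large $y$ this gives
\[
(\psi^*\sigma\psi)'\ge2(\mu y\cos2\delta-C_\delta)|\psi|^2\ge2(\mu y\cos2\delta-C_\delta)\,\psi^*\sigma\psi .
\]
Starting from $\psi=(1,0)^T$ and letting $x\to\infty$, we get $L(iy)\ge\mu y\cos2\delta-C_\delta$. This proves \eqref{type} as $y\to\infty$, and \eqref{inv} gives the other limit.

The function
\[
\Gamma:=\alpha+\beta+\log2-\tfrac12\log|\Delta^2-4|
\]
is superharmonic off the real axis and invariant under $\lambda\mapsto\bar\lambda$. Since $|\Delta^2-4|^{1/2}=|\rho-\rho^{-1}|$, we have $\Gamma\ge G\ge0$, and $\Gamma$ also satisfies \eqref{type}. In the proof of Proposition \ref{key} we now have $s\le C$ on $\R\setminus\{0\}$, and $s\le C_{x,t}(1+\Gamma)$ by \eqref{sbound}. Lemma \ref{PL}, applied in both half planes, gives $s\le C$. So Proposition \ref{key} holds for solutions in $\CC$.

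Next let $(t_j)$ be any sequence of times. Along a subsequence, $S_\pm(t_j)$ converge weakly in $L^2(0,1)$ to limits $S_\pm$ with $|S_\pm|\le1$, and the rotations $R(\chi(1,t_j))$ converge to some $R_\infty$. The solutions of \eqref{Psi} converge uniformly to the solution $\Psi$ of the limiting system, and $\Delta=\tr(R_\infty\Psi(1))$. Therefore
\[
L(iy)\le\mu y\int_0^1|S_+|\,dx+\mu y^{-1}\int_0^1|S_-|\,dx .
\]
By \eqref{type}, $|S_\pm|=1$ almost everywhere. On real symmetric traceless matrices the operator norm is Euclidean, so the convergence is strong. Hence $R(u(t_j))\to S_+S_-$ in $L^2$.

Now take two such sequences, with limits $S_\pm$ and $S_\pm'$, along which $\xi$ has the same limit. Repeat the proof of Proposition \ref{factor} for $0\le x\le1$, with $R(-\chi)\Phi$ in place of $\Phi$. The extra factor is unitary, independent of $\lambda$, and commutes with $J$. We obtain $Z(x,\cdot)$, holomorphic on $\C^*$, satisfying \eqref{Zsym} and \eqref{Zbound}. Thus $\log|Z|\le2\Gamma+C$.

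For real $\lambda$ the matrix $\Phi$ is unitary, the projections $P$ are orthogonal and $\theta_i$ is imaginary. So $Z$ is unitary there. By Lemma \ref{PL}, $|Z|\le1$ on $\C^*$. Hence $Z$ is independent of $\lambda$ and commutes with $J$. The analogue of \eqref{Zx} gives $S_\pm Z=ZS_\pm'$ almost everywhere. As $S_+'S_-'$ is a linear combination of $I$ and $J$,
\[
S_+S_-=ZS_+'S_-'Z^{-1}=S_+'S_-' .
\]
We conclude that $e^{iu(t)}=\mathcal F(\xi(t))$ for a continuous map $\mathcal F:\overline{\xi(\R)}\to L^2$. Item (i) follows as in the proof of Theorem \ref{T1}.

For (ii) it suffices to show that almost surely $\Delta^2-4$ has no multiple zero. If $u(0)$ is given a Gaussian instead of a uniform law and the weight is dropped, the null sets of the Gibbs measure do not change. We then have a Gaussian measure with dense Cameron--Martin space on the separable Banach space of pairs $(u-2\pi Qx,w)$.

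By Lemma \ref{generic}, the exceptional set is covered by countably many zero sets of analytic functions $H$, none of which vanishes on an open set. At any point there are $k\ge0$ and a Cameron--Martin vector $e$ with $\partial_e^kH\ne0$. Near that point, $H$ has only isolated zeros on each line parallel to $e$. The conditional measures on these lines have no atoms, so the zero set of $H$ is null.
\end{proof}

\section{Appendix A: Estimates of the fundamental solution}

For smooth solutions, the system $\Phi_x=U\Phi$, $\Phi_t=V\Phi$ is equivalent to
\begin{equation}\label{null}
(\partial_x+\partial_t)\Phi=2(-i\mu\lambda\sigma+\varphi J)\Phi,\qquad
(\partial_x-\partial_t)\Phi=2i\mu\lambda^{-1}R(-q)\sigma\,\Phi .
\end{equation}
Using $\sigma J=-J\sigma$, one finds the compatibility condition $q_{xx}-q_{tt}=16\mu^2\sin q$, which is \eqref{eq}. For data in $\HH^0$ we define $\Phi$ at $t=0$ by $\Phi_x=U\Phi$, and extend it by the second equation in \eqref{null}, whose coefficients are continuous. Then $\Phi$ is holomorphic in $\lambda$, has determinant $1$, and depends continuously on the data. By density it solves $\Phi_x=U\Phi$ for every $t$.

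\begin{lem}\label{A1}
For any solution in $\HH^0$ one has $\Phi(x+1,t)=\Phi(x,t)M$, and $\Delta$ is conserved. There is a constant unitary matrix $K_0$ such that
\begin{equation}\label{sym}
\Phi(-\lambda)=J\Phi(\lambda)J^{-1},\qquad \Phi(\bar\lambda)=K_0\overline{\Phi(\lambda)}K_0^{-1}.
\end{equation}
Furthermore,
\begin{gather}
\Delta(\lambda,(u,v))=(-1)^Q\,\Delta(-1/\lambda,(-u,v)),\label{inv}\\
\log|\Phi(x,t)|\le|x+t|\,\alpha+|x-t|\,\beta+C(1+|x|+|t|),\label{growth}\\
\log|\Phi(x,t)M\Phi(x,t)^{-1}|\le\alpha+\beta+2C,\label{Mxt}
\end{gather}
where $C$ depends only on $m$ and a bound for the energy. If $f=\sin$, one can take $C=0$, and $\Phi\in SU(2)$ for real $\lambda$.
\end{lem}

\begin{proof}
It suffices to treat smooth solutions. The first identity holds because $U$ and $V$ are periodic. It shows that $\Phi(x,t)M\Phi(x,t)^{-1}$ is the Floquet matrix of a translate of $z(t)$. So $\Delta$ is conserved, and \eqref{Mxt} follows from \eqref{growth}. The symmetries \eqref{sym} hold for $U$ and $V$, with $K_0=J$ if $f=\sin$ and $K_0=\sigma J$ if $f=\sinh$. The matrix $R(q/2)\Phi$ solves the $x$-equation for the data $(-u,v)$ at the parameter $-1/\lambda$. As $R(\pi Q)=(-1)^QI$, this gives \eqref{inv}.

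For \eqref{growth}, join $(0,0)$ to $(x,t)$ by the two displacements $\frac{x+t}2(1,1)$ and $\frac{x-t}2(1,-1)$. On the first segment use the first equation in \eqref{null}. On the second use
\[
(\partial_x-\partial_t)\big(R(q/2)\Phi\big)=\big(2i\mu\lambda^{-1}\sigma+\tfrac12(q_x-q_t)J\big)R(q/2)\Phi .
\]
The Hermitian parts of the terms containing $\sigma$ have norms $2\alpha$ and $2\beta$. If $f=\sin$, the remaining terms are skew-Hermitian and $R(q/2)$ is unitary, which proves the assertions in this case.

If $f=\sinh$, then $u$ is bounded, and so is $(\partial_x\mp\partial_t)(u_x\pm u_t)=m^2\sinh u$. Hence the integral of $|u_x\pm u_t|$ over a unit segment of direction $(1,\pm1)$ is controlled by its integral over a horizontal segment, and thus by the energy. Gronwall's inequality gives \eqref{growth}.
\end{proof}

\begin{lem}\label{A2}
Let $z\in\HH^0$.
\begin{itemize}
\item[(i)] $G$ is bounded on $\C^*$, and $\mathcal B$ contains intervals.
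\item[(ii)] There is $c>0$ such that $|\Delta^2-4|\ge ce^{2(\alpha+\beta)}$ on the circles $\mu|\lambda|^{\pm1}=(n+\frac12)\pi$, for all large $n$.
\item[(iii)] There is a compact annulus such that, for all data near $z$, the zeros of $\Delta^2-4$ outside it lie in discs $|\mu\lambda^{\pm1}-n\pi|<\pi/4$, each of which contains exactly two zeros.
\end{itemize}
\end{lem}

\begin{proof}
For a ZS system with a potential in $H^1$, the Floquet matrix is $e^{-i\mu\lambda\sigma}+O(e^\alpha/|\lambda|)$ as $|\lambda|\to\infty$; see \cite{GK}, Theorem 2.3, or \cite{KST}, Appendix A. By Gronwall's inequality, a change of the coefficients of size $\delta\le1$ in $L^1$ changes that matrix by $O(\delta e^\alpha)$.

Approximate $\varphi$ by a smooth function, and note that the last term of $U$ is $O(1/|\lambda|)$. It follows that for every $\varepsilon>0$ there are $r>0$ and a neighbourhood of $z$ on which
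\[
|\Delta-2\cos\mu\lambda|\le\varepsilon e^{\alpha}\qquad\text{for }|\lambda|\ge r .
\]
Outside the discs $|\mu\lambda-n\pi|<\pi/4$ one has $|\sin\mu\lambda|\ge ce^\alpha$. This gives (ii) near $\infty$ and, by Rouch\'e's theorem, (iii). For (i), use in addition that $\Delta$ is real on the real axis and that $\max(1,|\Delta|/2)\le e^L\le|M|$. The corresponding statements near $0$ follow from \eqref{inv}.
\end{proof}

\section{Appendix B: Auxiliary lemmas}

Both lemmas of this appendix are of a classical nature.

\begin{lem}\label{grass}
Let $B$ be a linear operator on a finite dimensional complex space $E$, and let $E_0\subset E$ be a subspace. There is an almost periodic curve $E^+(t)$ in the Grassmannian of $E$ with $\operatorname{dist}(e^{tB}E_0,E^+(t))\to0$ as $t\to+\infty$.
\end{lem}

\begin{proof}
The Pl\"ucker vector of $e^{tB}E_0$ solves a linear equation with constant coefficients. So it has the form $\sum e^{\nu t}t^k\eta_{\nu,k}$, where $\eta_{\nu,k}$ lies in the generalized eigenspace of $\nu$. Among the nonzero terms let $\nu_0$ be the largest real part of $\nu$. Among the terms with $\re\nu=\nu_0$ let $k_0$ be the largest power. After division by $t^{k_0}e^{\nu_0t}$, the vector equals
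\[
\eta(t)+O(1/t),\qquad\eta(t):=\sum_{\re\nu=\nu_0}e^{it\im\nu}\,\eta_{\nu,k_0}.
\]
The nonzero summands are linearly independent, so $|\eta(t)|$ is bounded below. Hence the line spanned by $\eta(t)$ is almost periodic in projective space. Its distance from the Grassmannian is almost periodic and tends to zero, so it vanishes identically.
\end{proof}

\begin{lem}\label{PL}
Let $\Gamma\ge0$ be superharmonic in the upper half plane, with $\Gamma(iy)=o(y+y^{-1})$ as $y\to\infty$ and as $y\to0+$. Let $s\le\Gamma$ be subharmonic there, with $\limsup s\le0$ at every point of $\R\setminus\{0\}$. Then $s\le0$.
\end{lem}

\begin{proof}
Fix $\lambda$ and let $r$ be large. In the half annulus with radii $1/r$ and $r$, the value $s(\lambda)$ is at most the integral of $\Gamma$ over the two arcs against harmonic measure. On the outer arc this measure is dominated by the harmonic measure of the half disc, which is at most $C_\lambda r^{-1}\sin\vartheta\,d\vartheta$. The harmonic measure of the half disc at $ir/2$ is at least $c\sin\vartheta\,d\vartheta$ on that arc. Since $\Gamma$ is nonnegative and superharmonic, the outer arc contributes at most $C_\lambda' r^{-1}\Gamma(ir/2)$, which tends to $0$. The map $\lambda\mapsto-1/\lambda$ reduces the inner arc to the outer one.
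\end{proof}

\section{Appendix C: Multiple zeros}

Let $f=\sinh$. Then $R(q)$ is positive definite and
\[
\sigma U+U^*\sigma=2\mu\im\lambda\,\big(I+|\lambda|^{-2}R(q)\big).
\]
Integrating along a Floquet solution, we find for an eigenvector $M\psi=\rho\psi$ and non-real $\lambda$ that
\begin{equation}\label{form}
\frac{(|\rho|^2-1)\,\psi^*\sigma\psi}{\im\lambda}>0 .
\end{equation}
In particular, $|\rho|=1$ only over $\mathcal B$, and $\mathcal Z$ is real.

\begin{lem}\label{poles}
For either equation, $\Theta_i$ is holomorphic on $D_i$ unless $\lambda_i$ is a non-real multiple zero of $\Delta^2-4$.
\end{lem}

\begin{proof}
At a simple zero, $\rho-\rho^{-1}$ is a local coordinate on $\Sigma$, and the odd function $\theta_i$ vanishes. So the claim follows from \eqref{Theta}.

Let $\lambda_i$ be a real zero of order $k\ge2$. If $f=\sin$, the projections $P$ are orthogonal for real $\lambda$. The meromorphic function $\Theta_i$ is then bounded on the real axis near $\lambda_i$, so it has no pole.

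If $f=\sinh$, write $\rho=\pm e^{\vartheta}$ near $\lambda_i$. The function $\vartheta^2$ is holomorphic in $\lambda$ and has a zero of order $k$. So the set $\{|\rho|=1\}=\{\vartheta^2\le0\}$ consists of $k$ arcs issuing from $\lambda_i$. They are all real, whence $k=2$. There are thus two sheets, and on each of them $\ell$ changes sign across the real axis.

By \eqref{form}, off that axis $\psi^*\sigma\psi$ is positive on one sheet and negative on the other. On each sheet the eigenline is a holomorphic map to the projective line. By the open mapping theorem, the strict signs persist at $\lambda_i$. So the two eigenlines remain distinct, and $P$ is holomorphic.
\end{proof}

\begin{lem}\label{generic}
Let $f=\sin$, and let $K\subset\C^*$ be compact. Near any point of $\HH^N$ or $\CC$, the data for which $\Delta^2-4$ has a multiple zero in $K$ lie in the zero set of a real analytic function $H$, which vanishes on no open set.
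\end{lem}

\begin{proof}
Enclose $K$ in an annulus whose boundary contains no zeros for the data considered. Let $H$ be the discriminant of the monic polynomial whose roots are the zeros of $\Delta^2-4$ in the annulus. It is an analytic function of $z$.

Suppose that $H$ vanishes on an open set. Near a point of that set where the number of distinct roots is maximal, the multiplicities are constant and the roots are analytic. So on a smaller open set there is an analytic function $\lambda(z)$ with $\Delta=\pm2$ and $\partial_\lambda\Delta=0$ at $(\lambda(z),z)$. By the chain rule, the derivative of $\Delta$ with respect to $z$ vanishes there too.

Take a smooth $z$ in this set for which $u$ is not constant, and let $\lambda=\lambda(z)$. The derivative of $M$ in the direction $(0,\phi)$, with $\phi$ smooth and periodic, is
\begin{equation}\label{dM}
-\frac14\,M\int_0^1\Phi^{-1}J\Phi\;\phi\,dx .
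\end{equation}
Its trace vanishes for all $\phi$. Hence the nilpotent matrix $B(x):=\Phi(M\mp I)\Phi^{-1}$ satisfies $\tr(BJ)=0$, which means that it is symmetric.

Suppose that $B\ne0$. Its range is then an eigenline $\C e$ of $J$, which by continuity does not depend on $x$. So $U$ preserves $\C e$. But
\[
U-\varphi J=-i\mu\big(\lambda-\lambda^{-1}R(-u)\big)\sigma
\]
anticommutes with $J$, so it must annihilate $e$. This means that $\lambda^2=e^{\pm iu(x)}$ for all $x$, contrary to the choice of $z$.

Therefore $M(\lambda(z),z)=\pm I$ for these $z$, and by density on the whole open set. Differentiating this identity, we see that \eqref{dM} is a multiple of $\partial_\lambda M$ for every $\phi$. So $\Phi^{-1}J\Phi$ stays in a fixed complex line. It has determinant $1$ and equals $J$ at $x=0$, hence it is identically $J$. Then $U$ commutes with $J$, so $U-\varphi J=0$. Again $u$ is constant, a contradiction.
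\end{proof}

\end{document}
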